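\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[The Porous Medium Free Boundary outside the Convex Hull]{The Porous Medium Free Boundary outside the Convex Hull of the Initial Support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We consider nonnegative solutions of the porous medium equation
  \[
   u_t = \Delta u^m, \qquad m>1,
  \]
 with compactly supported initial data. Outside the convex hull of the initial support we prove that the free boundary is $C^\infty$ at all times, with no nondegeneracy assumption on the data. We also prove that the positivity set is always a union of balls centered in this convex hull.
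\end{abstract}

\maketitle

\section{Introduction} \label{s:introduction}
 The density of a gas spreading through a porous medium is modeled by
  \begin{equation} \label{e:pme}
   u_t = \Delta u^m \quad \text{in } \R^n \times (0,\infty), \qquad u(\cdot,0)=u_0 \geq 0,
  \end{equation}
 where $m>1$. The pressure of the gas is $p = \frac{m}{m-1}u^{m-1}$. When $u_0$ has compact support the gas occupies a bounded region at each time, and the free boundary $\partial\{u>0\}$ separates it from the empty part of the medium.

 In one dimension the free boundary is smooth as soon as it moves \cite{av87}. In higher dimensions H\"older regularity was proved in \cite{cf80}. Singularities do occur: fronts may collide, and the pressure fails to be Lipschitz when a hole closes \cite{ag93}. Lipschitz regularity was obtained in \cite{cvw87} after the gas has overflowed a ball containing the initial support. Under a nondegeneracy condition on $u_0$ this was improved to $C^{1,\alpha}$ in \cite{cw90} and to $C^\infty$ in \cite{k99}. In \cite{kkv18} it was shown that flat free boundaries are smooth. This gives smoothness without the nondegeneracy condition, but only after a large time, when the solution is close to a Barenblatt profile. Smoothness for all times was proved in \cite{dhl01} for regular, nondegenerate data whose pressure has a concave square root. Local results for solutions that are monotone in a cone of directions are given in \cite{kz21}, where nondegeneracy is proved, and $C^{1,\alpha}$ regularity is obtained under further assumptions that include a Lipschitz bound.

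 These results leave open where, for general data, the free boundary can be singular before the asymptotic regime is reached. Our main result, Theorem \ref{t:smooth}, is that singularities never leave the convex hull $K$ of $\supp u_0$. At every free boundary point outside $K$, at any time and in any dimension, the free boundary is $C^\infty$, the pressure is $C^\infty$ up to it, and its speed is positive and finite. We also find a sharp bound for the curvature. In Theorem \ref{t:balls} we prove that $\{u(\cdot,t)>0\}$ is a union of balls centered in $K$, so that the principal curvatures at $x$ are at most $1/\dist(x,K)$. For Hele-Shaw flow in the plane such an inner ball property was proved by Gustafsson and Sakai \cite{gs03}, who examined its higher dimensional version in \cite{gs12}.

 \subsection{Outline}
 Section \ref{s:pme} collects known facts about \eqref{e:pme} and introduces the time integral $w$ of $u^m$, on which our arguments are based.
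 In Section \ref{s:geom} we show that $w$ is convex after a change of variables, and we deduce the inner ball property.
 In Section \ref{s:speed} two barriers give local lower and upper bounds for the speed of the free boundary.
 In Section \ref{s:growth} these bounds are turned into linear growth of the pressure.
 In Section \ref{s:reg} we show that blow-ups are planar waves and prove the main theorem.
 Section \ref{s:sing} gives consequences for the singular set and examples on sharpness.

 \subsection{Notation}
 We fix $n \geq 2$ and $m>1$. The initial datum $u_0 \geq 0$ is continuous, compactly supported, and not identically zero (see Remark \ref{r:data} for rougher data). Points of $\R^n$ are written $x=(x',x_n)$. The operators $\nabla$ and $\Delta$ act only on $x$.
 \begin{itemize}
  \item[-] $\gamma := m/(m-1)$ and $\kappa := 1/(n(m-1)+2)$.
  \item[-] $K$ is the convex hull of $\supp u_0$.
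  \item[-] $\Omega(t) := \{x \mid u(x,t)>0\}$.
  \item[-] $B_r(x)$ is the open ball of radius $r$ and center $x$, and $B_r := B_r(0)$.
  \item[-] $\partial_p Q$ is the parabolic boundary of a cylinder $Q = B_r(x) \times (t_1,t_2]$.
  \item[-] $w_\xi := \xi \cdot \nabla w$ for $\xi \in \R^n$.
 \end{itemize}
 The free boundary is $\Gamma := \partial\{u>0\} \cap \{t>0\}$.

\section{The Porous Medium Equation} \label{s:pme}
 Problem \eqref{e:pme} has a unique bounded weak solution. The following properties are classical and can be found in \cite{v07}. The H\"older continuity is from \cite{cf80}, (iii) is from \cite{ab79,bc81}, and (iv) is the Aleksandrov reflection principle used in \cite{cvw87}.

 \begin{proposition} \label{p:known}
  Let $u$ be the solution to \eqref{e:pme}.
  \begin{enumerate}
   \item[(i)] $u$ is bounded and continuous on $\R^n \times [0,\infty)$, and its support is bounded on bounded time intervals. For $t>0$ it is locally H\"older continuous, and it is $C^\infty$ where it is positive.
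   \item[(ii)] The comparison principle holds in $\R^n$ and in bounded cylinders.
   \item[(iii)] $t\,p(x,t)$ is nondecreasing in $t$.
   \item[(iv)] Let $K \subset H = \{x \cdot \xi \leq \lambda\}$ with $\xi \neq 0$, and let $x^*$ be the reflection of $x$ across $\partial H$. Then $u(x,t) \leq u(x^*,t)$ for $x \notin H$. In particular $u(\cdot,t)$ is nonincreasing in the direction $\xi$ in $\{x \cdot \xi \geq \lambda\}$.
  \end{enumerate}
 \end{proposition}

 Where it is positive the pressure satisfies
  \begin{equation} \label{e:pressure}
   p_t = (m-1)p\Delta p + |\nabla p|^2 .
  \end{equation}
 We will compare $p$ with translates of two explicit pressures. For $r,\tau>0$ these are the Barenblatt solution
  \begin{equation} \label{e:baren}
   \frac{\kappa}{2(t+\tau)}\Big( r^2 (1+t/\tau)^{2\kappa} - |x|^2 \Big)_+ , \qquad t \geq 0,
  \end{equation}
 and the quadratic solution
  \begin{equation} \label{e:quad}
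   \frac{\kappa |x|^2}{2(\tau - t)}, \qquad t<\tau .
  \end{equation}
 Define the arrival time $T(x) := \inf\{t>0 \mid u(x,t)>0\}$. Comparison with \eqref{e:baren} shows that $T$ is locally bounded, and comparison with \eqref{e:quad} shows that $T>0$ outside $\supp u_0$. By (iii), for $t>0$ we have $u(x,t)>0$ if and only if $t>T(x)$.

 As is customary for the Stefan problem, we integrate in time and set
  \[
   w(x,t) := \int_0^t u^m(x,s) \, ds .
  \]
 Then $\Delta w = u-u_0$. Since $w(\cdot,t)$ has compact support, it is a Newtonian potential of $u-u_0$, and so $\nabla w$ is continuous on $\R^n \times [0,\infty)$. For $t>0$ the functions $w$ and $u$ have the same zeros, and $\nabla w=0$ at these zeros because $w \geq 0$. For $x \notin \supp u_0$ and $t>0$ we have
  \begin{equation} \label{e:dual}
   \Delta w = u, \qquad w_t = u^m = (p/\gamma)^{\gamma} .
  \end{equation}
 By elliptic regularity, in this region $w$ is $C^2$ in $x$, and it is $C^\infty$ in $(x,t)$ where $u>0$.

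 The linearization of $w_t = (\Delta w)^m$ is the operator
  \[
   \cL := \partial_t - (m-1)p\,\Delta .
  \]
 Let $\xi, y \in \R^n$. At points where $u>0$ and $x \notin \supp u_0$, equations \eqref{e:pressure} and \eqref{e:dual} give
  \begin{equation} \label{e:identities}
   \begin{gathered}
    \cL w_\xi = \cL w_t = 0, \qquad \cL p = |\nabla p|^2, \\
    \cL w = -(m-1) w_t, \qquad \cL \big( (x-y)\cdot \nabla w \big) = -2m\, w_t .
   \end{gathered}
  \end{equation}
 The maximum principle for $\cL$ requires no regularity of $\Gamma$.

 \begin{lemma} \label{l:max}
  Let $Q = B_r(y) \times (t_1,t_2]$ with $t_1 \geq 0$. Let $h \in C(\overline Q)$ be smooth with $\cL h \leq 0$ in $Q \cap \{u>0\}$. If $h \leq 0$ on $\partial_p Q$ and on $Q \cap \{u=0\}$, then $h \leq 0$ in $Q$.
 \end{lemma}

 \begin{proof}
  Otherwise, for small $\epsilon>0$, the function $h-\epsilon(t-t_1)$ has a positive maximum. This is attained in $Q \cap \{u>0\}$, at a point where $h_t \geq \epsilon$ and $\Delta h \leq 0$. Then $\cL h>0$ there, which is a contradiction.
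 \end{proof}

 We will also need the theorem of Kienzler, Koch, and V\'azquez \cite[Theorem 1]{kkv18}, which we state in terms of the pressure.

 \begin{proposition} \label{p:flat}
  There exists $\delta = \delta(n,m)>0$ with the following property. Let $q$ be the pressure of a nonnegative solution of the porous medium equation, with $(0,0)$ on its free boundary. Suppose that for some unit vector $\nu$
   \begin{equation} \label{e:flat}
    (t - \nu \cdot x - \delta)_+ \leq q(x,t) \leq (t - \nu \cdot x + \delta)_+ \quad \text{in } \overline B_1 \times [-1,0].
   \end{equation}
  Then in $B_{1/2} \times (-1/2,0)$ the free boundary is a $C^\infty$ hypersurface, and $q$ is $C^\infty$ in its positivity set up to the free boundary.
 \end{proposition}

\section{Geometry of the Free Boundary} \label{s:geom}
 In this section we prove the inner ball property. The map
  \[
   \Phi(x) := (x',|x|^2)
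  \]
 is a homeomorphism of $\{x_n \geq 0\}$ onto the strictly convex set $P := \{z_n \geq |z'|^2\}$, and it is a diffeomorphism between the interiors. Segments in $P$ correspond to geodesics of the Poincar\'e metric of the half-space. The link between this metric and inner balls is due to Gustafsson and Sakai (see \cite{gs12}). We need the fact that one can slide along such a geodesic by a Euclidean motion.

 \begin{lemma} \label{l:motion}
  Let $x, \bar x \in \R^n$ and $d \in \R^n \setminus \{0\}$ satisfy $\Phi(\bar x) - \Phi(x) \in \R d$. Then there is a rigid motion $R$ with $Rx = \bar x$ such that
   \[
    \Phi(Ry) - \Phi(y) \in \R d \quad \text{for every } y \in \R^n .
   \]
 \end{lemma}

 \begin{proof}
  If $d'=0$, then $\bar x' = x'$ and we take a translation in the direction $e_n$. Otherwise we may normalize $d = (\omega,2c)$ with $|\omega|=1$. Then $\Phi(\bar y) - \Phi(y) \in \R d$ if and only if $y'$ and $\bar y'$ have the same component orthogonal to $\omega$ and
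   \[
    (y'\cdot \omega - c)^2 + y_n^2 = (\bar y' \cdot \omega - c)^2 + \bar y_n^2 .
   \]
  This says that $\bar y$ is obtained from $y$ by a rotation about the axis $\{y'\cdot\omega = c, \ y_n=0\}$. We take such a rotation carrying $x$ to $\bar x$.
 \end{proof}

 The next proof is a concavity maximum principle of the type introduced in \cite{k83}. The boundary is treated as a state constraint, as in \cite{all97}.

 \begin{theorem} \label{t:convex}
  Let $u$ be the solution to \eqref{e:pme} and assume $K \subset \{x_n \leq 0\}$. Define $v$ on $P \times [0,\infty)$ by $v(\Phi(x),t) = w(x,t)$ for $x_n \geq 0$. Then $v(\cdot,t)$ is convex for every $t$.
 \end{theorem}

 \begin{proof}
  Suppose $v(\cdot,t_2)$ is not convex. Let $\psi(x) := |x|^4 - x_n + 1 >0$, and for $\eta>0$ define $f(\Phi(x),t) := w(x,t) + \eta\psi(x)$ for $x_n \geq 0$. Write $z^\theta = (1-\theta)z^0 + \theta z^1$, and consider
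   \[
    \Psi := v(z^\theta,t) - (1-\theta) f(z^0,t) - \theta f(z^1,t) - \epsilon t
   \]
  for $z^0,z^1 \in P$, $\theta \in [0,1]$, and $t \in [0,t_2]$. We fix $\epsilon>0$ so that $\sup \Psi > \epsilon$ for all small $\eta$.

  The set $\{\Psi \geq \epsilon\}$ is compact. Indeed, $v$ is bounded for $t \leq t_2$, so on this set $(1-\theta)(z^0_n)^2 + \theta (z^1_n)^2$ is bounded. If $z^1 \to \infty$ along a sequence, then $\theta \to 0$, $\theta z^1 \to 0$, and $z^0$ stays bounded. Thus $z^\theta - z^0 \to 0$ and $\limsup \Psi \leq 0$, which is impossible. The same reasoning applies to $z^0$.

  We now work at a maximum point of $\Psi$. Since $\Psi>0$ there, we have $t>0$, $0<\theta<1$, and $z^0 \neq z^1$. Hence $z^\theta$ is an interior point of $P$. Let $x,x^0,x^1 \in \{x_n \geq 0\}$ be the preimages of $z^\theta,z^0,z^1$. Because $w(x,t)>0$, the point $x$ lies in a bounded set independent of $\eta$.

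  Suppose $x^0_n=0$, and replace $x^0$ by $x^0+he_n$ with $h>0$. Then $z^\theta$ and $v(z^\theta,t)$ change by $O(h^2)$. The value $w(x^0,t)$ does not increase by Proposition \ref{p:known}(iv), and $\psi(x^0)$ decreases by $h+O(h^2)$. So $\Psi$ increases for small $h$, which is impossible. Therefore $x^0_n>0$, and likewise $x^1_n>0$.

  From now on we omit the variable $t$. Differentiating $\Psi$ in $z^0$, $z^1$, and $\theta$ gives
   \[
    \nabla f(z^0) = \nabla f(z^1) = \nabla v(z^\theta), \qquad f(z^1)-f(z^0) = \nabla v(z^\theta)\cdot(z^1-z^0).
   \]
  So one affine function $\ell$ is tangent to $f$ at both $z^0$ and $z^1$. The function $g := w + \eta\psi - \ell\circ\Phi$ then vanishes together with its gradient at $x^0$ and $x^1$.

  Lemma \ref{l:motion} with $d = z^1-z^0$ provides rigid motions $R_i$ with $R_ix = x^i$. For $y$ near $x$ the points $\Phi(R_0y)$, $\Phi(y)$, $\Phi(R_1y)$ are collinear, so
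   \[
    \Phi(y) = (1-\vartheta(y))\Phi(R_0y) + \vartheta(y)\Phi(R_1y)
   \]
  for a smooth function $\vartheta$ with $\vartheta(x)=\theta$. Inserting these points in $\Psi$, we see that
   \[
    y \mapsto w(y) - \ell(\Phi(y)) - (1-\vartheta(y))\,g(R_0y) - \vartheta(y)\,g(R_1y)
   \]
  has a local maximum at $x$, so its Laplacian there is nonpositive. The terms containing derivatives of $\vartheta$ vanish, and the constant $\Delta(\ell\circ\Phi)$ cancels. Let $\bar u := (1-\theta)u(x^0) + \theta u(x^1)$. Since $\Delta\psi = 4(n+2)|x|^2$ and $(1-\theta)|x^0|^2 + \theta|x^1|^2 = |x|^2$, we obtain from \eqref{e:dual} that
   \[
    u(x) \leq \bar u + 4(n+2)\eta|x|^2 .
   \]
  On the other hand $\partial_t \Psi \geq 0$ at the maximum, and so
   \[
    u(x)^m \geq (1-\theta)u(x^0)^m + \theta u(x^1)^m + \epsilon \geq \bar u^m + \epsilon .
   \]
  As $u$ and $|x|$ are bounded independently of $\eta$, these two inequalities are incompatible when $\eta$ is small.
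 \end{proof}

 Applying Theorem \ref{t:convex} to a well chosen half-space gives the inner balls.

 \begin{theorem} \label{t:balls}
  Let $u$ be the solution to \eqref{e:pme} and let $t>0$. Then $\Omega(t)$ is a union of open balls with centers in $K$. Every $x \in \partial\Omega(t) \setminus K$ lies on the boundary of a ball that is contained in $\Omega(t)$ and has its center in $K$.
 \end{theorem}

 \begin{proof}
  Fix $x \in \Omega(t)$ and let
   \[
    V := \{c \in \R^n \mid |x-c| < \dist(c,\R^n\setminus\Omega(t))\}.
   \]
  This set is open and contains $x$. It is convex, being the intersection of the half-spaces $\{c \mid |x-c|<|y-c|\}$ over $y \notin \Omega(t)$. We must show that $V$ meets $K$. If it does not, we can choose coordinates so that $K \subset \{y_n \leq 0\}$ and $V \subset \{y_n>0\}$. In particular $x_n>0$.

  Let $\ell$ be the affine function tangent to $v(\cdot,t)$ at $\Phi(x)$, and write
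   \[
    q(y) := \ell(\Phi(y)) = \alpha + b\cdot y' - k|y|^2 .
   \]
  By Theorem \ref{t:convex} we have $q \leq w(\cdot,t)$ in $\{y_n \geq 0\}$. Since $q$ is even in $y_n$, Proposition \ref{p:known}(iv) extends this inequality to $\R^n$. Thus $\{q>0\}$ is contained in the bounded set $\Omega(t)$, and it contains $x$. If $k \leq 0$ it would contain the ray $\{x+he_n \mid h>0\}$, so $k>0$. Then $\{q>0\}$ is a ball with center on $\{y_n=0\}$. This center belongs to $V$, which is a contradiction.

  For the last statement take $x^j \in \Omega(t)$ with $x^j \to x$, and $c^j \in K$ with $|x^j-c^j| < \dist(c^j,\R^n\setminus\Omega(t))$. Any limit point $c$ of the $c^j$ lies in $K$ and satisfies $B_{|x-c|}(c) \subset \Omega(t)$.
 \end{proof}

\section{Speed of the Free Boundary} \label{s:speed}
 The level sets of $w$ move with normal speed $w_t/|\nabla w|$. In this section we bound this quotient from both sides. For the lower bound we localize by adding $|x-y|^2$, a device familiar from the obstacle problem \cite{c77}. Here it has to be added to the pressure.

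 \begin{lemma} \label{l:slow}
  Let $E \subset \R^n \setminus \supp u_0$ be compact and let $t_2>0$. Then there is a constant $C$ such that
   \[
    |\nabla w| \leq C w_t \quad \text{in } E \times [0,t_2].
   \]
 \end{lemma}

 \begin{proof}
  Fix $0<\rho<\dist(E,\supp u_0)$ and $y \in E$, and let $g := p + |x-y|^2$. Where $u>0$ we have $\cL g = |\nabla p|^2 - 2n(m-1)p$. Since $(m-1)(\gamma-1)=1$,
   \[
    \cL (g^\gamma) = \gamma g^{\gamma-2}\Big( g|\nabla p|^2 - 2n(m-1)pg - p|\nabla g|^2 \Big).
   \]
  By the Cauchy-Schwarz inequality,
   \[
    p|\nabla g|^2 \leq \big( \sqrt p\,|\nabla p| + 2\sqrt p\,|x-y| \big)^2 \leq g\,\big(|\nabla p|^2 + 4p\big).
   \]
  As $p \leq g$, it follows that $\cL(g^\gamma) \geq -Ng^\gamma$ with $N := \gamma(2n(m-1)+4)$. Hence $\cL(e^{Nt}g^\gamma) \geq 0$.

  Let $M$ be the supremum of $|\nabla w|$ on $\R^n \times [0,t_2]$, and let $|\xi|=1$. We apply Lemma \ref{l:max} in $B_\rho(y) \times (0,t_2]$ to
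   \[
    h := w_\xi - M\rho^{-2\gamma}e^{Nt}g^\gamma .
   \]
  We have $h \leq 0$ on the lateral boundary because $g \geq \rho^2$ there. We have $h \leq 0$ where $t=0$ or $u=0$ because $w_\xi=0$ there. So $h \leq 0$ in the cylinder. At $x=y$ this reads $w_\xi \leq Cp^\gamma$, and \eqref{e:dual} finishes the proof.
 \end{proof}

 For the upper bound we would like to multiply $w_t$ by a cutoff function. This produces an error of size $|\nabla p|\,w_t$, and we have no bound for $\nabla p$. Adding $p$ to the cutoff absorbs the error.

 \begin{lemma} \label{l:cutoff}
  Let $\zeta(x,t)$ be smooth. At points where $u>0$ and $x \notin \supp u_0$,
   \[
    \cL\big((\zeta+p)w_t\big) \leq \big( |\zeta_t| + (m-1)p|\Delta\zeta| + m^2|\nabla\zeta|^2 \big)\, w_t .
   \]
 \end{lemma}

 \begin{proof}
  From \eqref{e:dual} we have $(m-1)p\nabla w_t = m w_t\nabla p$. With \eqref{e:identities} this gives
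   \[
    \cL\big((\zeta+p)w_t\big) = \big( \cL\zeta - 2m\nabla p\cdot\nabla\zeta - (2m-1)|\nabla p|^2 \big)\,w_t .
   \]
  Now use $2m-1 \geq 1$ and $2m|\nabla p||\nabla\zeta| \leq |\nabla p|^2 + m^2|\nabla\zeta|^2$.
 \end{proof}

 \begin{proposition} \label{p:speed}
  Let $x_0 \notin K$ and $t_0 := T(x_0)$. Then there are a unit vector $e$ and a constant $L \geq 1$ such that in a neighborhood of $(x_0,t_0)$
   \begin{equation} \label{e:speed}
    |\nabla w| \leq Lw_t, \qquad w_t \leq -Lw_e .
   \end{equation}
  Moreover, for $x,y$ near $x_0$ and small $h \geq 0$,
   \begin{equation} \label{e:lip}
    |T(x)-T(y)| \leq L|x-y|, \qquad T(x+he) \geq T(x) + h/L .
   \end{equation}
 \end{proposition}

 \begin{proof}
  We apply Lemma \ref{l:slow} on a closed ball around $x_0$, with $t_2$ larger than the supremum of $T$ on that ball. This gives the first inequality in \eqref{e:speed}, so $w$ is nondecreasing along the directions $(\xi,L|\xi|)$. Since $w(x,t)>0$ exactly when $t>T(x)$, the first inequality in \eqref{e:lip} follows.

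  Let $y_0$ be the point of $K$ closest to $x_0$, let $d := |x_0-y_0|$, and let $e := (x_0-y_0)/d$. Then $e\cdot(x_0-y) \geq d$ for all $y \in K$. As $K$ is compact, there are $\sigma>0$ and $0<\rho<\sigma d$ such that $\xi\cdot(x-y)>0$ whenever $y \in K$, $|x-x_0| \leq \rho$, and $|\xi-e| \leq \sigma$. For such $x$ and $\xi$, Proposition \ref{p:known}(iv) gives $w_\xi(x,t) \leq 0$. The vector $\xi=(x-y_0)/d$ is admissible, and so
   \begin{equation} \label{e:cone}
    \sigma|\nabla w| \leq -w_e, \qquad (x-y_0)\cdot\nabla w \leq 0 \qquad \text{in } \overline B_\rho(x_0) \times [0,\infty).
   \end{equation}

  Let $Q := B_\rho(x_0) \times (t_0/2,2t_0]$. Choose a smooth $\zeta$ with $\zeta \leq -\sup p$ on $\partial_pQ$ and $\zeta \geq 1$ near $(x_0,t_0)$. By Lemma \ref{l:cutoff} there is $A>0$ with $\cL((\zeta+p)w_t) \leq Aw_t$ in $Q \cap \{u>0\}$. By \eqref{e:identities} the function
   \[
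    (\zeta+p)w_t + \frac{A}{2m}(x-y_0)\cdot\nabla w
   \]
  is then a subsolution for $\cL$. It is nonpositive on $\partial_pQ$ by \eqref{e:cone}, and it vanishes where $u=0$. By Lemma \ref{l:max} it is nonpositive in $Q$. Near $(x_0,t_0)$ we conclude that $w_t \leq C|\nabla w| \leq -C\sigma^{-1}w_e$. After enlarging $L$ this is the second inequality in \eqref{e:speed}.

  Finally, $w$ is now nonincreasing along $(e,1/L)$ near $(x_0,t_0)$. Since $w(x,T(x))=0$, we obtain $w(x+he,T(x)+h/L)=0$. This is the second inequality in \eqref{e:lip}.
 \end{proof}

 In particular, the part of $\Gamma$ lying over $\R^n\setminus K$ is exactly the graph of $T$.

\section{Growth of the Pressure} \label{s:growth}
 We next show that the pressure grows linearly away from the free boundary. This will give compactness for the blow-ups. We keep the notation of Proposition \ref{p:speed}.

 \begin{proposition} \label{p:growth}
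  Let $x_0 \notin K$. There are $c,C>0$ such that in a neighborhood of $(x_0,t_0)$
   \begin{equation} \label{e:growth}
    c\,(t-T(x))_+ \leq p(x,t) \leq C\,(t-T(x))_+
   \end{equation}
  and
   \begin{equation} \label{e:wwt}
    w(x,t) \leq C\,(t-T(x))_+\, w_t(x,t).
   \end{equation}
 \end{proposition}

 \begin{proof}
  We work in a small cylinder around $(x_0,t_0)$ in which \eqref{e:speed} and \eqref{e:lip} hold, and in which both $t$ and $T(x)$ lie in $[2t_0/3,4t_0/3]$. For $s \leq t$ in this interval, Proposition \ref{p:known}(iii) gives $p(x,s) \leq 2p(x,t)$. Integrating $w_t=(p/\gamma)^\gamma$ in time we obtain \eqref{e:wwt}, and also $r\,p(x,t)^\gamma \leq Cw(x,t+r)$ for small $r>0$.

  If $|x-y| \leq r$ and $s \geq t+(L+1)r$, then $w(x,t+r) \leq w(y,s)$ by \eqref{e:speed}. For such points of the cylinder we therefore have
   \begin{equation} \label{e:harnack}
    r\,p(x,t)^\gamma \leq C\,(s-T(y))_+\,p(y,s)^\gamma .
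   \end{equation}
  Now let $x_1$ be close to $x_0$, let $r>0$ be small, and set $t_1 := T(x_1)$ and $s := t_1+(L+2)r$.

  For the lower bound, consider $Q := B_r(x_1) \times (t_1-Lr,t_1+r]$. By \eqref{e:lip} the pressure vanishes on the bottom of $Q$. The quadratic solution
   \[
    \frac{\kappa|x-x_1|^2}{2(t_1+2r-t)}
   \]
  is at least $\kappa r/(2L+4)$ on the lateral boundary. It vanishes at $(x_1,t_1+r)$, where $p$ is positive. By the comparison principle, $p>\kappa r/(2L+4)$ at some point of the lateral boundary. Then \eqref{e:harnack} gives $p(x_1,s) \geq cr$. As $r$ is arbitrary, this is the lower bound in \eqref{e:growth}.

  For the upper bound, write $p(x_1,t_1+r) = Mr$. If $y \in B_r(x_1)$, then $s-T(y) \leq (2L+2)r$. So \eqref{e:harnack} gives $p(\cdot,s) \geq c_0Mr$ in $B_r(x_1)$, with $c_0>0$ independent of $x_1$ and $r$. Starting at time $s$, we may then place below $p$ the Barenblatt solution \eqref{e:baren} centered at $x_1$ with $\tau = \kappa r/(2c_0M)$. It follows that $\Omega(s+r)$ contains the ball with center $x_1$ and radius $r(1+2c_0M/\kappa)^\kappa$. By \eqref{e:lip} it does not contain $x_1+L(L+3)re$. Hence
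   \[
    (1+2c_0M/\kappa)^\kappa \leq L(L+3),
   \]
  which bounds $M$.
 \end{proof}

\section{Regularity of the Free Boundary} \label{s:reg}
 We again fix $x_0 \notin K$ and $t_0 = T(x_0)$. For $r>0$ define
  \[
   p_r(x,t) := \frac{p(x_0+rx,t_0+rt)}{r}, \qquad w_r(x,t) := \frac{w(x_0+rx,t_0+rt)}{r^{\gamma+1}},
  \]
 and $T_r(x) := (T(x_0+rx)-t_0)/r$. Let $u_r$ be the density whose pressure is $p_r$. Equations \eqref{e:pressure} and \eqref{e:dual} are invariant under this scaling, and hence so are \eqref{e:identities} and Lemmas \ref{l:max} and \ref{l:cutoff}. On any fixed bounded set, \eqref{e:speed}, \eqref{e:lip}, \eqref{e:growth}, and \eqref{e:wwt} hold for the rescaled functions with the same constants once $r$ is small.

 \begin{lemma} \label{l:compact}
  There is a sequence $r_k \to 0$ along which $T_r$, $p_r$, $w_r$ converge locally uniformly to functions $T_*$, $p_*$, $w_*$. We have $T_*(0)=0$, and the limits satisfy \eqref{e:lip} and \eqref{e:growth} globally. In
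   \[
    U := \{(x,t) \mid t>T_*(x)\}
   \]
  the functions $p_r$ and $w_r$ converge locally uniformly with all their derivatives. Every time slice of $U$ is nonempty and connected.
 \end{lemma}

 \begin{proof}
  By \eqref{e:lip}, $T_r \to T_*$ along a sequence. On compact subsets of $U$, \eqref{e:growth} confines $p_r$ between two positive constants. There the equation is uniformly parabolic, and interior estimates \cite{lsu68} give a subsequence converging with all derivatives. We set $p_*=0$ outside $U$. The upper bound in \eqref{e:growth} makes the convergence locally uniform in $\R^{n+1}$. Then $w_r(x,t) = \int_{T_r(x)}^t u_r^m(x,s)\,ds$ converges locally uniformly as well. Its derivatives converge in $U$ by \eqref{e:dual} and elliptic estimates.

  By \eqref{e:lip} we have $T_*(x-he) \leq T_*(x)-h/L$ for $h \geq 0$. So each slice $\{T_*<t\}$ is stable under translation by $-he$, and it contains the translate of any given segment when $h$ is large. It is therefore nonempty and connected.
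 \end{proof}

 We now classify the blow-up. The scheme is to improve a direction of monotonicity in the interior and carry the gain to the free boundary, as in \cite{cw90}. Lemma \ref{l:cutoff} supplies the barrier.

 \begin{lemma} \label{l:classify}
  There is $a \in \R^n\setminus\{0\}$ such that
   \[
    p_*(x,t) = \frac{(t-a\cdot x)_+}{|a|^2} \quad \text{for } t \leq 0.
   \]
 \end{lemma}

 \begin{proof}
  We write $p_k,w_k,T_k$ for the rescalings with $r=r_k$. Fix $i \in \{1,\ldots,n\}$ and let
   \[
    \Lambda := \limsup_{(x,t)\to(x_0,t_0),\ u>0} \ \frac{\partial_iw}{\partial_tw},
   \]
  which is finite by \eqref{e:speed}. The quotient is invariant under the scaling. So $h_* := \Lambda\partial_tw_* - \partial_iw_*$ is nonnegative in $U$, and there it solves $\partial_th_* = (m-1)p_*\Delta h_*$. We claim that $h_*=0$ in $U\cap\{t<0\}$.

  Suppose instead that $h_*(y,s)>0$ at a point of $U$ with $s<0$. Any $(x,t) \in U$ with $t>s$ can be joined to $(y,s)$ inside $U$ by a horizontal path to $(y,t)$ followed by a vertical segment. The strong maximum principle then gives $h_*>0$ in $U\cap\{t>s\}$.

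  Let $Q := B_1\times(s/2,1]$, and let $\Lambda_k$ be the supremum of $\partial_iw_k/\partial_tw_k$ over $\overline Q\cap\{p_k>0\}$. Since $Q$ is a neighborhood of the origin, $\Lambda_k\to\Lambda$. We set
   \[
    h_k := \Lambda_k\partial_tw_k - \partial_iw_k \geq 0 \quad \text{in } \overline Q .
   \]
  The $p_k$ are uniformly bounded on $\overline Q$ for large $k$. So we can choose one smooth $\zeta$ with $\zeta+p_k \leq -1$ on $\partial_pQ$ for all large $k$, and with $\zeta \geq 1$ near the origin. By Lemma \ref{l:cutoff} and \eqref{e:identities} there is $A>0$, independent of $k$, such that
   \[
    \varphi_k := (\zeta+p_k)\partial_tw_k + Aw_k
   \]
  is a subsolution for the rescaled operator $\cL$ in $Q\cap\{p_k>0\}$. The $\varphi_k$ are uniformly bounded on $\overline Q$.

  On $\partial_pQ$ we have $\varphi_k \leq Aw_k-\partial_tw_k$. By \eqref{e:wwt} there is $\sigma>0$, independent of $k$, such that $\varphi_k \leq 0$ on $\partial_pQ\cap\{t-T_k(x) \leq \sigma\}$. For large $k$ the rest of $\partial_pQ$ lies in the compact set
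   \[
    \overline Q\cap\{t-T_*(x) \geq \sigma/2\} \subset U\cap\{t>s\},
   \]
  on which $h_k$ converges uniformly to the positive function $h_*$. Hence there is $\mu>0$ such that $\mu\varphi_k \leq h_k$ on $\partial_pQ$ for all large $k$. Both functions vanish where $p_k=0$, so Lemma \ref{l:max} gives $\mu\varphi_k \leq h_k$ in $Q$. Near the origin this implies $h_k \geq \mu\partial_tw_k$, that is,
   \[
    \frac{\partial_iw_k}{\partial_tw_k} \leq \Lambda_k-\mu \quad \text{where } p_k>0 .
   \]
  By the definition of $\Lambda$ we obtain $\Lambda \leq \Lambda_k-\mu$. This is false for large $k$, and the claim is proved.

  Applying the claim for each $i$, we find $a \in \R^n$ with $\nabla w_* = -a\,\partial_tw_*$ in $U\cap\{t<0\}$. Differentiating in $t$ gives $\nabla p_* = -a\,\partial_tp_*$ there. If $u_*$ is the density with pressure $p_*$, then by \eqref{e:dual}
   \[
    u_* = \Delta w_* = |a|^2\partial_t^2w_* = |a|^2u_*\,\partial_tp_* .
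   \]
  Thus $a \neq 0$, $\partial_tp_* = |a|^{-2}$, and $\nabla p_* = -a|a|^{-2}$. The set $U\cap\{t<0\}$ is connected, since its slices are connected and any two of them are joined by a vertical segment. By \eqref{e:lip} its closure contains the origin, where $p_*=0$. So $p_* = (t-a\cdot x)/|a|^2$ on this set.

  For $t<0$ the slice $\{p_*(\cdot,t)>0\}$ is then a nonempty open subset of the half-space $\{a\cdot x<t\}$. It is relatively closed by the continuity of $p_*$, so it is the whole half-space. This proves the formula for $t<0$, and by continuity for $t=0$.
 \end{proof}

 We can now prove our main result.

 \begin{theorem} \label{t:smooth}
  Let $u$ be the solution to \eqref{e:pme}, and let $K$ be the convex hull of $\supp u_0$. Then $T \in C^\infty(\R^n\setminus K)$ with $\nabla T \neq 0$, and over $\R^n\setminus K$ the free boundary is the graph $\{t=T(x)\}$. The pressure is $C^\infty$ on $\{(x,t) \mid x \notin K,\ t \geq T(x)\}$, and on the graph
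   \[
    p_t = |\nabla p|^2 > 0 .
   \]
 \end{theorem}

 \begin{proof}
  Fix $x_0 \notin K$, and let $a$ be as in Lemma \ref{l:classify}. Proposition \ref{p:flat} gives regularity only before the base point, so we apply it at a slightly later free boundary point. Let $y_k := e/k$ and $s_k := T_k(y_k)$. By \eqref{e:lip} we have $s_k>0$ for large $k$, and $s_k\to0$. The function
   \[
    q_k(x,t) := |a|\,p_k(y_k+x,\ s_k+|a|t)
   \]
  is the pressure of a solution with $(0,0)$ on its free boundary. Let $\nu := a/|a|$, $\ell := t-\nu\cdot x$, and $Z := \overline B_1\times[-1,0]$. By Lemmas \ref{l:compact} and \ref{l:classify}, $q_k\to\ell_+$ uniformly on $Z$.

  Let $\delta$ be as in Proposition \ref{p:flat}. For large $k$, uniform convergence gives the lower bound in \eqref{e:flat} on $Z$, and the upper bound on $Z\cap\{\ell \geq -\delta/2\}$. If $(x,t) \in Z$ and $\ell \leq -\delta/2$, then $p_*(x-\delta e/2,|a|t)=0$ by Lemma \ref{l:classify}. Hence by \eqref{e:lip}
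   \[
    T_*(x) \geq T_*(x-\delta e/2) + \frac{\delta}{2L} \geq |a|t + \frac{\delta}{2L}.
   \]
  Since $T_k\to T_*$ locally uniformly, $q_k$ vanishes at all such points when $k$ is large. So \eqref{e:flat} holds for $q_k$.

  In the coordinates of $q_k$ the point $(x_0,t_0)$ is $(-y_k,-s_k/|a|)$, which lies in $B_{1/2}\times(-1/2,0)$ for large $k$. By Proposition \ref{p:flat}, near $(x_0,t_0)$ the free boundary is a $C^\infty$ hypersurface and $p$ is $C^\infty$ up to it. On this hypersurface $p_t>0$ by \eqref{e:growth}, and $p_t=|\nabla p|^2$ by \eqref{e:pressure}. The implicit function theorem now shows that $T$ is $C^\infty$ near $x_0$, with $\nabla T = -\nabla p/p_t \neq 0$.
 \end{proof}

 Combining Theorems \ref{t:balls} and \ref{t:smooth} we obtain a curvature bound that does not depend on $m$, $t$, or the size of the data. Our sign convention gives balls positive curvature.

 \begin{corollary} \label{c:curvature}
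  For every $t>0$ the set $\partial\Omega(t)\setminus K$ is a $C^\infty$ hypersurface. Its principal curvatures at $x$ are at most $1/\dist(x,K)$.
 \end{corollary}

 \begin{proof}
  Outside $K$ we have $\partial\Omega(t) = \{T=t\}$, and $\nabla T \neq 0$. The interior tangent ball given by Theorem \ref{t:balls} has radius at least $\dist(x,K)$.
 \end{proof}

 \begin{remark} \label{r:data}
  Theorem \ref{t:smooth} and Corollary \ref{c:curvature} remain true when $u_0 \geq 0$ is only integrable with compact support. In that case $u(\cdot,\epsilon)$ is continuous for $\epsilon>0$, and its support lies in any given neighborhood of $K$ when $\epsilon$ is small \cite{v07}. We apply both results with initial time $\epsilon$ and let $\epsilon\to0$.
 \end{remark}

\section{The Singular Set} \label{s:sing}
 We call a point of $\Gamma$ regular if near it $\Gamma$ is a $C^\infty$ graph $\{t=T(x)\}$, and $p$ is $C^\infty$ up to $\Gamma$ with $\nabla p \neq 0$. The singular set $S_u$ consists of the remaining points of $\Gamma$. Theorem \ref{t:smooth} says that
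  \[
   S_u \subset K\times(0,\infty).
  \]
 There are two situations in which this accounts for the entire moving free boundary. The first needs none of the concavity or nondegeneracy assumed in \cite{dhl01}. The second gives a geometric criterion for the onset of the eventual smoothness proved in \cite{kkv18}.

 \begin{corollary} \label{c:global}
  Let $u$ be the solution to \eqref{e:pme}.
  \begin{enumerate}
   \item[(i)] If $\{u_0>0\}$ is convex, then every $(x,t) \in \Gamma$ with $x \notin \partial\{u_0>0\}$ is regular.
   \item[(ii)] If $K \subset \Omega(t_1)$ for some $t_1>0$, then every $(x,t) \in \Gamma$ with $t \geq t_1$ is regular.
  \end{enumerate}
 \end{corollary}

 \begin{proof}
  The sets $\Omega(t)$ increase with $t$. In (i) we have $K = \overline{\{u_0>0\}}$, and no point of $\Gamma$ lies over $\{u_0>0\}$. In (ii) no point of $\Gamma$ with $t \geq t_1$ lies over $K$. In both cases $x \notin K$, and Theorem \ref{t:smooth} applies.
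 \end{proof}

 The convex hull cannot be replaced by $\supp u_0$ in Theorem \ref{t:smooth}. To see this, take two copies of \eqref{e:baren} with $r<1$, centered at $\pm e_1$. The sum of their densities solves \eqref{e:pme} until the supports touch at the origin. Thus for small $|h|$
  \[
   T(he_1) = \tau\Big(\frac{1-|h|}{r}\Big)^{1/\kappa} - \tau ,
  \]
 and $T$ is not differentiable at $0$. This singular point lies outside $\supp u_0$, and its distance $r$ from $\partial K$ can be made as small as we wish.

 The constant $1$ in Corollary \ref{c:curvature} is also optimal. For a single solution \eqref{e:baren} the free boundary is a sphere of radius $R(t)\to\infty$, and it lies at distance $R(t)-r$ from $K$.

\end{document}
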